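\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Gmf}{\mathbf{G}_m^{\mathrm{for}}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Ainf}{\mathrm{A}_{\mathrm{inf}}}
\newcommand{\Acris}{\mathrm{A}_{\mathrm{cris}}}
\newcommand{\Bp}{\mathrm{B}_{\mathrm{dR}}^{+}}
\newcommand{\Bo}{\mathrm{B}^{\circ}}
\newcommand{\Wf}{W^{\circ\circ}}
\newcommand{\Dual}[1]{\widehat{#1}}

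\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Integral $p$-adic Hodge theory for N\'eron models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the N\'eron model of an abelian variety over a complete discretely valued field $K$ of mixed characteristic $(0,p)$ with perfect residue field. We give formulas, in terms of the $p$-adic Tate module $T$ alone, for the formal group of $A$, for the unipotent radical and the $p$-part of the component group of its closed fiber, and for the lattice in de~Rham cohomology defined by the canonical extension of Mazur and Messing. For instance, the Cartier module of $A$ is the module of Galois invariants in $T(-1)\otimes W(\OO_C)$. There is no hypothesis on the reduction of $A$, on $p$, or on the ramification of $K$. As applications, we extend Tate's theorem on homomorphisms to N\'eron models, recover Cais' integral structure on the de~Rham cohomology of a curve from \'etale cohomology, and prove an exactness bound that is uniform in the abelian variety. We also show that in degree two, \'etale cohomology does not functorially determine the lattice given by a regular model.
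\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero, uniformizer $\pi$, perfect residue field $k$ of characteristic $p>0$, and absolute ramification index $e$. Let $C$ be the completion of an algebraic closure of $K$, and $G_K$ the absolute Galois group. Consider an abelian variety $A_K$ over $K$ with dual $\Dual{A}_K$, and write $A$ and $\Dual{A}$ for their N\'eron models. Mazur and Messing \cite[I, \S5]{MM} prolong the universal vector extension $E(A_K)$ to a smooth $R$-group, the {\em canonical extension}
\begin{equation}\label{canext}
0\longrightarrow \omega_{\Dual{A}}\longrightarrow \E(A)\longrightarrow A\longrightarrow 0 .
\end{equation}
We thus have two integral structures attached to $A_K$, one in \'etale and one in de~Rham cohomology:
\[
H(A):=T_p(A_K)(-1)=H^1_{\et}(\Dual{A}_{\overline K},\Z_p),\qquad
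M(A):=\Lie\E(A)\subset H^1_{\dR}(\Dual{A}_K/K).
\]
For Jacobians, Cais \cite{CaisNeron} identified $M(A)$ with a lattice built from the dualizing sheaf of a model of the curve, and he proposed $M(A)$ as the substitute for the Dieudonn\'e module when the reduction is bad. His stated motivation for studying such lattices \cite[\S1]{CaisDualizing} was the $p$-adic Hodge theory of the tower of modular curves, whose members become semistable only over large wildly ramified extensions.

After inverting $p$, the comparison theorem computes $M(A)$ from $H(A)$. The problem considered here is to do this integrally, and more generally to find out how much of $A$ is encoded in $H(A)$. For good reduction the starting point is the following result \cite{Tate}.

\begin{theorem}[Tate]\label{Tthm}
Let $A$ and $B$ be abelian schemes over $R$. Then $\Lie A_K=(H(A)\otimes C)^{G_K}$, and every $G_K$-homomorphism $T_p(A_K)\to T_p(B_K)$ comes from a unique homomorphism $A[p^\infty]\to B[p^\infty]$ over $R$.
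\end{theorem}

With additive reduction there is no $p$-divisible group over $R$, and the formal group of $A$ has infinite height. The obvious candidate $(H(A)\otimes\OO_C)^{G_K}$ for $\Lie A$ is in general too large (Example \ref{twistex}). We show that one gets the right answer on replacing $\OO_C$ by its ring of $p$-typical Witt vectors. Put
\[
N(A):=\bigl(H(A)\otimes W(\OO_C)\bigr)^{G_K}=\Hom_{G_K}\bigl(T_p(\Dual{A}_K),W(\OO_C)\bigr),
\]
and let $w_0:W(\OO_C)\to\OO_C$ be the initial component. Let $\Wf\subset W(\OO_C)$ consist of the vectors whose components lie in the maximal ideal $\m_C$ and tend to zero. By a {\em polydisc algebra} we mean a ring $S=R\langle x_1,\dots,x_a\rangle[[y_1,\dots,y_b]]$, with the $(p,y)$-adic topology and pointed by the origin. We write $\Lambda(S)$ for the $\Z_p$-module of units of $\OO_C\langle x\rangle[[y]]$ with value $1$ at the origin.

\begin{theorem}\label{main}
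Let $A$ be the N\'eron model of any abelian variety over $K$.
\begin{enumerate}
\item\label{mainCart} The Cartier module of the formal group of $A$ is $N(A)$. In particular,
\[
\Lie A=w_0\bigl(N(A)\bigr)\quad\text{inside}\quad \Lie A_K=(H(A)\otimes C)^{G_K}.
\]
\item\label{mainU} Let $\U$ be the formal completion of $A$ along the unipotent radical $U$ of $A_k^0$. Then $\U$ is the formal spectrum of a polydisc algebra, and on pointed polydisc algebras it represents the group functor $S\rightsquigarrow (H(A)\otimes\Lambda(S))^{G_K}$.
\item\label{mainPhi} Let $\Phi$ be the group of geometric components of $A_k$ and $I\subset G_K$ the inertia group. Then $\Phi[p^\infty]$ is the quotient of $H^1(I,H(A)\otimes\Wf)^{V=1}$ by its maximal divisible subgroup.
\end{enumerate}
\end{theorem}

Part (\ref{mainCart}), applied to $A$ and $\Dual{A}$, gives the two graded pieces of $M(A)$. To obtain $M(A)$ itself we need one more ring. Let $\Bo:=\theta^{-1}(\OO_C)\subset\Bp$, let $\xi_r$ generate the kernel of the standard surjection $\Ainf\to W_r(\OO_C)$, and put
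\[
\mathrm{P}_r:=\Bo/\xi_r\Bo .
\]
Both $\Bo$ and $W(\OO_C)$ map to $\mathrm{P}_r$. After choosing a generator of $\Z_p(1)$, the Weil pairing therefore gives a $\mathrm{P}_r$-valued pairing $\langle\cdot,\cdot\rangle$ between $H(A)\otimes\Bo$ and $N(\Dual{A})$.

\begin{theorem}\label{maindR}
Let $A$ be the N\'eron model of any abelian variety over $K$, and choose $r\geq1$ with $p^{r-1}(p-1)>e$. Under the comparison isomorphism $H^1_{\dR}(\Dual{A}_K/K)=(H(A)\otimes\Bp)^{G_K}$, we have
\[
M(A)=\bigl\{u\ :\ \theta(u)\in w_0(N(A))\ \text{ and }\ \langle u,\delta\rangle=0\text{ in }\mathrm{P}_r\text{ for all }\delta\in N(\Dual{A})\bigr\}.
\]
\end{theorem}

All of these expressions are functors of the Galois lattice, so we obtain a version of Theorem \ref{Tthm} for arbitrary reduction.

\begin{corollary}\label{TateNeron}
Let $A$ and $B$ be N\'eron models of abelian varieties over $K$. Every $G_K$-homomorphism $T_p(A_K)\to T_p(B_K)$ functorially induces homomorphisms between their formal groups over $R$, between the unipotent radicals of their closed fibers, and between the $p$-parts of their component groups. The induced map on de~Rham cohomology carries $M(A)$ into $M(B)$.
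\end{corollary}

In \S\ref{applications} we deduce that Cais' lattice for a curve is computed by its \'etale cohomology. We also draw two consequences whose statements do not mention Tate modules. First, if $A_K$ is an abelian subvariety of $B_K$, then the cokernel of $\omega_B\to\omega_A$ is killed by $\pi^{\lceil e/(p-1)\rceil}$, and so by $p$. Raynaud's exactness theorem \cite[\S7.5, Theorem 4]{BLR} gives surjectivity, but requires semistable reduction and $e<p-1$. Second, the multiplication of Witt vectors bounds the base change conductor of any twist of $A_K$. Along the way we note that $M(A)$ and $M(\Dual{A})$ are dual to each other (Proposition \ref{duality}), as asked in \cite[Question 5.8]{CaisNeron}.

Let us compare these results with earlier work. For smooth proper schemes over $R$, Bhatt, Morrow and Scholze \cite{BMS} recover integral de~Rham cohomology from \'etale cohomology under torsion-freeness hypotheses. \v{C}esnavi\v{c}ius and Koshikawa \cite{CK} do the same for semistable schemes. \v{C}esnavi\v{c}ius \cite{Ces} used a duality theorem of Raynaud to relate $H(A)$ and $M(A)$ with no restriction on the reduction, but we know of no earlier result that computes one lattice from the other beyond the semistable case. For $\ell\neq p$, Grothendieck proved that $\Phi[\ell^\infty]$ is the torsion subgroup of $H^1(I,T_\ell(A_K))$ \cite[Exp.~IX, \S11]{SGA7}. Kim--Marshall \cite{KM} and Gunton \cite{Gunton} gave formulas at $\ell=p$ for semistable reduction. On the generic fiber, it is known from work of Tate, Fontaine \cite{Fontaine} and Fargues \cite{Fargues} that the Tate module determines the analytic group of topologically $p$-torsion points; see also \cite{NSZ}. We rely on that description. The Galois cohomology of Witt vectors of rings of integers, with trivial coefficients, was studied by Hesselholt \cite{Hesselholt}.

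Here is an outline of the proofs. Over a finite extension of $K$ the reduction is semistable, and the formal group $\G$ of the new N\'eron model is $p$-divisible. Its Lie algebra with Galois action does not suffice to recover $\Lie A$, because an invariant tangent vector need not be tangent to an invariant formal curve. By the N\'eron mapping property, however, the invariant {\em curves} in $\G$ are exactly the curves in $A$. In \S\ref{witt} we use Cartier duality to embed $\G$ into a formal torus over $\OO_C$, and we show that every invariant curve in this torus lies in $\G$. Since $p$-typical curves in $\Gm$ are Witt vectors, this leads to Theorem \ref{main}. For Theorem \ref{maindR}, proved in \S\ref{derham}, we lift an element of $N(A)$ from $W_r(\OO_C)$ to $\Ainf$. Dieudonn\'e theory and the base change lemma of \S\ref{basechange} show that the lift approximates an element of $M(A)$, with an error that is integral up to the factor $(\zeta_{p^r}-1)^{-1}$. Since $K$ is discretely valued, this error does not matter once $r$ is large.

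The restriction to degree one is not an artifact of the method. In Proposition \ref{degreetwo} we give two abelian surfaces over $\Q_2$ and a Galois-equivariant isomorphism of their integral $H^2_{\et}$ that does not respect the lattices of $2$-forms on regular models. We do not treat equal characteristic or imperfect residue fields.

\bigskip
\noindent{\bf Conventions and Notation:}
Tensor products with $H(A)$ or $T_p(A_K)$ are over $\Z_p$. We write $w_n$ for the ghost components of a Witt vector and $V$ for the Verschiebung. In Theorem \ref{main}(\ref{mainPhi}), cohomology is that of the abstract group $I$. Fix a generator $\varepsilon=(\zeta_{p^n})_n$ of $\Z_p(1)$, and put $t=\log[\varepsilon]$. For $r$ as in Theorem \ref{maindR}, put
\[
\lambda:=[\varepsilon^{1/p^r}]-1,\qquad \xi_r:=([\varepsilon]-1)/\lambda .
\]
There is a surjection $\Ainf\to W_r(\OO_C)$ with ghost components $\theta,\theta\varphi,\dots,\theta\varphi^{r-1}$ and kernel $\xi_r\Ainf$ \cite[\S3]{BMS}. As $\theta(\lambda)=\zeta_{p^r}-1$ is nonzero and has smaller valuation than $\pi$, the element $\lambda$ is a unit of $\Bp$ and
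\begin{equation}\label{lambda}
\xi_r\Bo=t\lambda^{-1}\Bo\supset\Fil^2\Bp,\qquad K\cap\lambda^{-1}\Bo=R .
\end{equation}
We use freely that $C^{G_L}=L$ and $C(j)^{G_L}=0$ for $j\ne0$ and $L/K$ finite, the latter also after an unramified twist \cite[\S3.3]{Tate}.

\tableofcontents

\section{Canonical extensions and base change}\label{basechange}

In this section we relate $M(A)$ to the universal extension of a $p$-divisible group over a finite extension of $R$.

By \cite[I, \S5]{MM} (see also \cite[\S2]{CaisNeron}), on smooth $R$-schemes $A$ represents the functor of extensions of $\Dual{A}^0$ by $\Gm$, and $\E(A)$ represents the functor of rigidified extensions. There is thus a universal extension $\PP$, which is a $\Gm$-torsor on $A\times\Dual{A}^0$ prolonging the Poincar\'e bundle, and $\E(A)$ is the $A$-scheme of splittings of $\Lie\PP\to\Lie\Dual{A}\otimes_R\OO_A$. Put $D:=\Lie E(A_K)=M(A)[1/p]$. For any vector extension we write $q$ for the projection on Lie algebras, so that we have an exact sequence
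\[
0\longrightarrow\omega_{\Dual{A}}\longrightarrow M(A)\xrightarrow{\ q\ }\Lie A\longrightarrow0 .
\]

Fix a finite Galois extension $L/K$, with valuation ring $R'$, over which $A_K$ has semistable reduction. Let $A'$ and $\Dual{A}'$ be the N\'eron models over $R'$, and let $h:A_{R'}\to A'$ and $\Dual{h}:\Dual{A}_{R'}\to\Dual{A}'$ be the maps prolonging the identity. The formal group $\G$ of $A'$ has finite height, so we may regard it as a connected $p$-divisible group over $R'$. The Lie algebra $D_0$ of its universal vector extension \cite[IV, \S1]{Messing} sits in an exact sequence of finite free $R'$-modules
\[
0\longrightarrow\omega_0\longrightarrow D_0\xrightarrow{\ q\ }\Lie\G\longrightarrow0 .
\]
Over each $R'/p^n$ the restriction of $\E(A')$ to $\G$ is a vector extension of $\G$, and so receives a unique map from the universal one. On Lie algebras we get a map $i:D_0\to M(A')\subset D\otimes_KL$ compatible with $q$.

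\begin{lemma}\label{bc}
We have $i(\omega_0)\subset\omega_{\Dual{A}}\otimes_RR'$. For each $u\in M(A)$ there is $u_0\in D_0$ with $u-i(u_0)\in\omega_{\Dual{A}}\otimes_RR'$.
\end{lemma}

\begin{proof}
Let $\PP'$ be the universal extension on $A'\times\Dual{A}'^{\,0}$. The torsors $\PP_{R'}$ and $(h\times\Dual{h})^*\PP'$ on the smooth $R'$-scheme $A_{R'}\times\Dual{A}^0_{R'}$ are identified on the generic fiber, compatibly with their trivializations along $A_{R'}\times\{0\}$. The divisor of this identification is a combination of components of the closed fiber. Each such component meets $A_{R'}\times\{0\}$, because $\Dual{A}^0$ has geometrically connected fibers. The divisor is therefore zero, and the two extensions are isomorphic over $R'$.

Pulling back splittings now gives a homomorphism $A_{R'}\times_{A'}\E(A')\to\E(A)_{R'}$ which is the identity on generic fibers. On Lie algebras, this says that
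\[
\{u'\in M(A')\ :\ q(u')\in\Lie A\otimes_RR'\}\subset M(A)\otimes_RR' .
\]
The left side contains $i(\omega_0)$. It also contains $i(u_0)$ for any $u_0\in D_0$ with $q(u_0)=q(u)$, and such a $u_0$ exists since $\Lie A\subset\Lie\G$. Both assertions follow, as the kernel of $q$ on $M(A)\otimes_RR'$ is $\omega_{\Dual{A}}\otimes_RR'$.
\end{proof}

The same description of $\E(A)$ lets one run Deligne's construction of the de~Rham pairing over $R$. We will not need the result later.

\begin{proposition}\label{duality}
The duality between $H^1_{\dR}(\Dual{A}_K/K)$ and $H^1_{\dR}(A_K/K)$ restricts to a perfect pairing $M(A)\times M(\Dual{A})\to R$.
\end{proposition}

\begin{proof}
On $A^0\times\Dual{A}^0$, the torsor $\PP$ is the unique biextension prolonging the Poincar\'e biextension \cite[Exp.~VIII, \S7]{SGA7}. Pull it back to $\E(A)^0\times\E(\Dual{A})^0$. The tautological splitting over the first factor gives a partial connection in the direction of the second factor, and symmetrically. Together these form a connection relative to $R$. Its curvature at the origin restricts to an $R$-valued pairing on $M(A)\times M(\Dual{A})$. Over $K$ this is Deligne's pairing \cite[10.2.7]{Deligne}, which agrees up to sign with the usual one \cite{ColemanDuality}. It vanishes on $\omega_{\Dual{A}}\times\omega_A$ and induces, up to sign, the evaluation pairings on $\omega_{\Dual{A}}\times\Lie\Dual{A}$ and $\Lie A\times\omega_A$. These are perfect over $R$.
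\end{proof}

\section{N\'eron models and Witt vectors}\label{witt}

In this section we prove Theorem \ref{main}. We keep the notation of \S\ref{basechange}, and put $T=T_p(A_K)$, $H=H(A)$, $T_0=T_p(\G)$ and $H_0=T_0(-1)$.

The action of $\Gal(L/K)$ on $A_L$ extends to $A'$, so $G_K$ acts semilinearly on $\G_{\OO_C}$. Hence $T_0$ is a $G_K$-stable saturated submodule of $T$. As a $G_L$-module, $T/T_0$ is an extension of two unramified modules \cite[Exp.~IX, \S5]{SGA7}, and therefore
\begin{equation}\label{vanish}
\bigl((H/H_0)\otimes C\bigr)^{G_L}=0 .
\end{equation}
Cartier duality identifies $\Hom(\G_{\OO_C},\Gmf)$ with $\Hom(T_0,\Z_p(1))$. Equivalently, there is a unique homomorphism of formal groups over $\OO_C$
\[
\chi:\G_{\OO_C}\longrightarrow H_0\otimes\Gmf
\]
inducing the identity on $T_0$. By uniqueness it is $G_K$-equivariant. Tate \cite[\S4.1]{Tate} shows that $d\chi:\Lie\G\otimes_{R'} C\to H_0\otimes C$ is injective and identifies $\Lie\G[1/p]$ with $(H_0\otimes C)^{G_L}$. Using (\ref{vanish}) and taking invariants under $\Gal(L/K)$, we get
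\begin{equation}\label{HT}
\Lie A_K=(H_0\otimes C)^{G_K}=(H\otimes C)^{G_K}.
\end{equation}
From now on we suppress $d\chi$ from the notation.

The next lemma is a special case of Fargues' classification \cite{Fargues}. We recall the argument.

\begin{lemma}\label{cartesian}
The map $\chi$ identifies the rigid generic fiber $\G_C^{\an}$ with the closed analytic subgroup $Z:=\log^{-1}(\Lie A_K\otimes_KC)$ of $(H_0\otimes\Gmf)^{\an}_C$.
\end{lemma}

\begin{proof}
Both groups are \'etale over $\Lie A_K\otimes_KC$ by the logarithm. On $C$-points both logarithms are surjective with kernel $T_0\otimes\Q_p/\Z_p$ \cite[\S2.4]{Tate}. Thus $\chi:\G_C^{\an}\to Z$ is \'etale and bijective on $C$-points. It carries a small ball subgroup $\G_1$ isomorphically onto an open subgroup $Z_1$. For each $n$, the map $[p^n]^{-1}\G_1\to[p^n]^{-1}Z_1$ is a morphism of finite \'etale covers of $Z_1$ which is bijective on points, so it is an isomorphism. As $n$ grows, these subgroups form admissible covers of $\G_C^{\an}$ and $Z$.
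\end{proof}

For a polydisc algebra $S$, let $A(S)_*$ be the group of $R$-morphisms $\Spf S\to A$ that send the origin to the identity section.

\begin{lemma}\label{Upoly}
The pointed formal scheme $\U$ is the formal spectrum of a polydisc algebra, and every element of $A(S)_*$ factors through $\U$.
\end{lemma}

\begin{proof}
As $k$ is perfect, $U$ is an affine space. Its conormal bundle in $A_k$ is trivial, by translation. The formal scheme $\U$ is affine, so we may lift coordinates on $U$ and a basis of the conormal bundle to functions $x_i$ and $y_j$ on $\U$ that vanish on the identity section. Since $A$ is smooth, the resulting map $R\langle x\rangle[[y]]\to\OO(\U)$ is an isomorphism on the graded rings for the ideal $(\pi,y)$, and hence is an isomorphism. For the second assertion, the reduced subscheme of $\Spf S$ is an affine space, and every map from it to the semiabelian variety $A_k^0/U$ is constant.
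\end{proof}

\begin{proposition}\label{discs}
For each polydisc algebra $S$, the composite $\chi\circ h$ induces an isomorphism
\[
A(S)_*\xrightarrow{\ \simeq\ }(H_0\otimes\Lambda(S))^{G_K}=(H\otimes\Lambda(S))^{G_K},
\]
functorially in $S$ and in $A_K$.
\end{proposition}

\begin{proof}
Put $S'=S\otimes_RR'$, and let $\G(S')_*$ be the group of pointed morphisms $\Spf S'\to\G$ over $R'$.

\medskip\noindent{\bf Step 1:} We show that $h$ induces a bijection $A(S)_*\to\G(S')_*^{\Gal(L/K)}$. The identity component of the closed fiber of $A'$ is semiabelian, so any pointed map $\Spf S'\to A'$ factors through $\G$. The map is thus well defined.

By Lemma \ref{Upoly} and the injectivity of $S\to R[[x,y]]$, an element of $A(S)_*$ is determined by its Taylor expansion at the origin. As $h$ is an isomorphism over $L$, our map is injective.

Conversely, $\G$ is the formal spectrum of a completed local ring of $A'$. An invariant element of $\G(S')_*$ therefore gives an invariant point of the scheme $A'$ with values in $S'$. By Galois descent we obtain a point of $A_K(S[1/p])$. The map $R\to S$ is flat with geometrically regular fibers, so by Popescu's theorem \cite{Popescu} the algebra $S$ is a filtered colimit of smooth $R$-algebras. The N\'eron mapping property then gives $A_K(S[1/p])=A(S)$. The completion of the resulting point of $A(S)$ is the required preimage.

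\medskip\noindent{\bf Step 2:} We show that $\chi$ induces a bijection $\G(S')_*^{\Gal(L/K)}\to(H\otimes\Lambda(S))^{G_K}$. It is injective by Lemma \ref{cartesian}. Let $F$ be an element of the target. The coefficients of the formal power series $\log F\in H\otimes C[[x,y]]$ are invariant, so they lie in $\Lie A_K\subset H_0\otimes C$ by (\ref{HT}). The image of $F$ in $(H/H_0)\otimes\Lambda(S)$ thus has logarithm zero and is trivial. Hence $F\in H_0\otimes\Lambda(S)$.

Let $\mathscr{S}$ be the rigid generic fiber of $\Spf S$ over $C$, a product of closed and open unit discs. The analytic functions on $\mathscr{S}$ that are bounded by $1$ form the ring $\OO_C\langle x\rangle[[y]]$. An element of $\Lambda(S)$ is congruent to $1$ modulo $y$ and $\m_C$, because the units of a polynomial ring over a field are constant. We may therefore view $F$ as an analytic map $\mathscr{S}\to(H_0\otimes\Gmf)^{\an}_C$, and it factors through $Z$ by what we know about $\log F$. By Lemma \ref{cartesian}, $F=\chi\circ f$ for a unique pointed analytic map $f:\mathscr{S}\to\G_C^{\an}$, which is $G_K$-invariant by uniqueness.

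Choose coordinates on $\G$ over $R'$. The coordinates of $f$ have absolute value less than $1$ at every point, so they lie in $\OO_C\langle x\rangle[[y]]$ and vanish modulo $y$ and $\m_C$. Their coefficients are fixed by $G_L$, and so lie in $R'$. Thus $f\in\G(S')_*^{\Gal(L/K)}$.
\end{proof}

We also need the corresponding statement for points, which goes back to Tate and Fontaine. Let $A(K)\langle p\rangle$ be the group of $a\in A_K(K)$ with $p^na\to0$. It is the preimage of $A(k)[p^\infty]$ under reduction.

\begin{lemma}\label{points}
The map $\chi$ extends to an isomorphism $A(K)\langle p\rangle\simeq(H\otimes(1+\m_C))^{G_K}$.
\end{lemma}

\begin{proof}
The subgroup $\G(\m_C)$ of $A_K(C)$ is open and $p$-divisible. Hence the group of $a\in A_K(C)$ with $p^na\to0$ is $\G(\m_C)+A_K(C)[p^\infty]$. Extend $\chi$ to this group by the identification $A_K(C)[p^\infty]=H\otimes\mu_{p^\infty}(C)$. The extension is equivariant, and by the five lemma it is an isomorphism onto the preimage of $\Lie A_K\otimes_KC$ under $\log:H\otimes(1+\m_C)\to H\otimes C$. This preimage contains every invariant element, by (\ref{HT}).
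\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (\ref{mainU}) is Lemma \ref{Upoly} together with Proposition \ref{discs}.

For (\ref{mainCart}), take $S=R[[y]]$ with one variable. Then $A(S)_*$ is the group of curves in the formal group of $A$, and the Cartier module is its subgroup of $p$-typical curves \cite{Zink}. The isomorphism of Proposition \ref{discs} is induced by base change and a homomorphism of formal groups, so it commutes with all the operators of Cartier theory. In particular it matches the $p$-typical curves on the two sides. The $p$-typical curves of $\Gmf$ over $\OO_C$ are identified with $W(\OO_C)$, equivariantly, by the Artin--Hasse exponential
\[
a\longmapsto \mathrm{AH}(a,y):=\exp\Bigl(\sum_{n\geq0}w_n(a)\,y^{p^n}/p^n\Bigr).
\]
The Cartier module is thus $N(A)$, and moreover
\begin{equation}\label{NinH0}
N(A)\subset H_0\otimes W(\OO_C).
\end{equation}
Every element of $\Lie A$ is tangent to a $p$-typical curve, and the tangent vector of $\mathrm{AH}(a,y)$ is $w_0(a)$. This proves (\ref{mainCart}).

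For (\ref{mainPhi}), we may replace $K$ by the completion of its maximal unramified extension, so that $k$ is algebraically closed and $I=G_K$. For a nilpotent nonunital $\Z_{(p)}$-algebra $\mathfrak{n}$, let $W^{\mathrm{fin}}(\mathfrak{n})$ be the group of Witt vectors with finitely many nonzero components. The map $(a_j)_j\mapsto\prod_j\mathrm{AH}(a_j,x^j)$ is an isomorphism
\begin{equation}\label{decomp}
\bigoplus_{j\geq1,\ p\nmid j}W^{\mathrm{fin}}(\mathfrak{n})\simeq1+x\,\mathfrak{n}[x],
\end{equation}
and the sequence
\[
0\longrightarrow W^{\mathrm{fin}}(\mathfrak{n})\xrightarrow{1-V}W^{\mathrm{fin}}(\mathfrak{n})\xrightarrow{\mathrm{AH}(\cdot,1)}1+\mathfrak{n}\longrightarrow0
\]
is exact. Indeed, all terms are exact functors of $\mathfrak{n}$, and both claims are clear when $\mathfrak{n}^2=0$. Take $\mathfrak{n}=\mathfrak{a}/p^n\mathfrak{a}$ for a principal ideal $\mathfrak{a}\subset\m_C$. Pass to the limit over $n$, noting that the transition maps are surjective, and then to the union over $\mathfrak{a}$. This gives an exact sequence
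\[
0\longrightarrow\Wf\xrightarrow{1-V}\Wf\longrightarrow1+\m_C\longrightarrow0 .
\]
By Lemma \ref{points}, the group $H^1(I,H\otimes\Wf)^{V=1}$ is therefore the cokernel of
\begin{equation}\label{evalone}
(H\otimes\Wf)^{G_K}\longrightarrow A(K)\langle p\rangle .
\end{equation}

In the limit, (\ref{decomp}) yields equivariant homomorphisms $\Wf\to\Lambda(R\langle x\rangle)$ and $\Lambda(R\langle x\rangle)\to\Wf$, given by $a\mapsto\mathrm{AH}(a,x)$ and $(a_j)_j\mapsto\sum_ja_j$. Both commute with evaluation at $x=1$. By Proposition \ref{discs}, the image of (\ref{evalone}) is thus the set of values at $x=1$ of elements of $A(R\langle x\rangle)_*$. By Lemma \ref{Upoly} these values lie in $\U(R)$. Every point of $\U(R)$ occurs, as one sees by joining it to the origin by a straight line in the coordinates of that lemma.

As $\U(R)$ is the preimage of $U(k)$ in $A(R)$, the cokernel of (\ref{evalone}) is $(A(k)/U(k))[p^\infty]$. The group $(A_k^0/U)(k)$ is divisible, so this cokernel is an extension of the finite group $\Phi[p^\infty]$ by the divisible group $(A_k^0/U)(k)[p^\infty]$.
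\end{proof}

\begin{example}\label{twistex}
Let $K=\Q_2$, and let $A_K$ be the twist of a Tate curve by the quadratic character of $\Q_2(\sqrt{-1})$. Then $H_0$ is this character, and $(H\otimes\OO_C)^{G_K}=\sqrt{-1}\,\Z_2$. Suppose that $a_0=b\sqrt{-1}$ is the initial component of an element $(a_0,a_1,\dots)$ of $N(A)$. Then $a_1\in\Z_2[\sqrt{-1}]$, and the ghost component $-b^2+2a_1$ lies in $\sqrt{-1}\,\Z_2$, so $b$ is even. Together with Proposition \ref{sandwich} below, this gives $\Lie A=2\sqrt{-1}\,\Z_2$.
\end{example}

\begin{remark}\label{anyH}
Let $H$ be any finite free $\Z_p$-module with a continuous action of $G_K$, and put $N=(H\otimes W(\OO_C))^{G_K}$. Then $V$ is injective on $N$, the module $N$ is $V$-adically complete, and $N/VN$ is an $R$-submodule of the finite free module $(H\otimes\OO_C)^{G_K}$. By Cartier theory, $N$ defines a smooth formal group over $R$. Thus the formal N\'eron model extends to a functor on all Galois lattices.
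\end{remark}

\section{Proof of the de~Rham comparison}\label{derham}

In this section we prove Theorem \ref{maindR}. We first make the comparison isomorphism explicit.

We use its construction by means of the universal extension, due to Fontaine--Messing and Coleman; see \cite[Note added in proof]{ColemanHT}, and \cite{Colmez}, \cite{Wintenberger} for arbitrary reduction. Given $\tau=(a_n)_n\in T$, choose a bounded sequence of lifts $\tilde a_n\in E(A_K)(\Bp)$ of the points $a_n\in A_K(C)$, and put
\begin{equation}\label{period}
\rho(\tau):=\log\lim_{n\to\infty}p^n\tilde a_n\in D\otimes_K\Bp .
\end{equation}
After inverting $t$, the map $\rho$ becomes an equivariant isomorphism of filtered modules. Identify $T\otimes\Bp$ with $H\otimes t\Bp$, and use $\rho^{-1}$ to view $D\otimes_K\Bp$ inside $H\otimes\Bp[1/t]$. Then
\[
H\otimes t\Bp\subset D\otimes_K\Bp\subset H\otimes\Bp,
\]
with $D=(H\otimes\Bp)^{G_K}$ and $\omega_{\Dual{A}_K}=(H\otimes t\Bp)^{G_K}$.

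The same recipe defines a period map $\rho_0:T_0\to D_0\otimes_{R'}\Bp$ for $\G$. Up to sign, it is the crystalline period map, obtained by evaluating the covariant Dieudonn\'e functor on $T_0=\Hom(\Q_p/\Z_p,\G_{\OO_C})$. It gives an identification
\begin{equation}\label{Xi}
D_0\otimes_{R'}\Bp=\{x\in H_0\otimes\Bp\ :\ \theta(x)\in\Lie A_K\otimes_KC\},
\end{equation}
under which $\theta$ restricts to $q$ on $D_0$. For these standard facts about $p$-divisible groups, see \cite[\S6]{Faltings} and \cite[\S\S3.2, 3.5, 5.1]{SWModuli}.

Write $\Dual{H}=H(\Dual{A})$. The Weil pairing $H\times\Dual{H}\to\Z_p(-1)$ becomes, by means of $\varepsilon$, a perfect pairing $\langle\cdot,\cdot\rangle$ with values in $\Z_p$. Since $C(-1)^{G_K}=0$ and the ghost map of $W(\OO_C)$ is injective,
\begin{equation}\label{orth}
\langle\Lie A_K,\Lie\Dual{A}_K\rangle=0\ \text{ in }C,\qquad\langle N(A),N(\Dual{A})\rangle=0\ \text{ in }W(\OO_C).
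\end{equation}
The following compatibilities are well known for good reduction. We verify them in general.

\begin{lemma}\label{compat}
\begin{enumerate}
\item\label{c1} The map $i:D_0\to D\otimes_KL$ is induced by the inclusion $H_0\subset H$. For $u\in D$ we have $\theta(u)=q(u)$.
\item\label{c2} If $\eta\in\omega_{\Dual{A}_K}\subset D$, and $y\in\Dual{H}\otimes\Bp$ satisfies $\theta(y)\in\Lie\Dual{A}_K$, then
\[
\langle\eta,y\rangle\equiv\pm\,t\cdot\eta(\theta(y))\pmod{\Fil^2\Bp}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{c1}) For $\tau\in T_0$ we may compute $\rho_0(\tau)$ with integral lifts to the universal extension of $\G$. Their images are integral points of $\E(A')$, hence bounded, so $\rho(\tau)=i(\rho_0(\tau))$. It follows that $\theta=q$ on $i(D_0)$. Both maps vanish on $\omega_{\Dual{A}_K}$, which together with $i(D_0)$ spans $D\otimes_KL$.

(\ref{c2}) We may write $\eta=\sum_j\rho(\tau_j)b_j$ with $\tau_j\in T$ and $b_j\in\Bp$. It therefore suffices to prove the following. Let $\tau=(a_n)_n\in T$, let $\Dual{\G}$ be the formal group of $\Dual{A}'$, and let $\chi_\tau$ be the character of $\Dual{\G}_{\OO_C}$ given on torsion points by Weil pairing with $\tau$. Then $\theta\rho(\tau)=\pm\, d\chi_\tau$ in $\omega_{\Dual{A}_K}\otimes_KC$, with a sign independent of $\tau$.

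On the product of the Raynaud uniformizations of $A_C$ and $\Dual{A}_C$, the Poincar\'e bundle is pulled back from the Poincar\'e bundle of a formal abelian scheme \cite[\S6]{BL}. The latter is trivial on the product of any affine open with the formal group of the dual. Hence $A_C^{\an}$ is covered by finitely many affinoids $Y$ such that $\PP$ has a section $z$ over $Y\times\Dual{\G}_C^{\an}$, which we normalize to be the unit section along $Y\times\{0\}$. Choose such a chart for each $a_n$, and put $z_n=z(a_n,\cdot)$. The derivatives of the $z_n$ at the origin are splittings of $\Lie\PP_{a_n}\to\Lie\Dual{A}_C$, and they form a bounded sequence of lifts $\tilde a_n\in E(A_K)(C)$. Any such sequence computes $\theta\rho(\tau)=\lim p^n\tilde a_n$.

As $p^na_n=0$, there is a unique character $f_n:\PP_{a_n}\to\Gm$ restricting to the $p^n$-th power on $\Gm$. Put $g_n=f_n\circ z_n$. By the definition of the group law on rigidified extensions, $p^n\tilde a_n=\pm\, dg_n(0)$. An invertible function on an open unit polydisc with value $1$ at the origin lies in $1+(s)\OO_C[[s]]$, where $s$ denotes the coordinates. The $p^n$-th powers of such functions tend to $1$ uniformly in the $(p,s)$-adic topology. Both $g_{n+1}/g_n$ and $g_n(b+b')/g_n(b)g_n(b')$ are $p^n$-th powers of such functions. So the $g_n$ converge to a character $g$ of $\Dual{\G}_{\OO_C}$, and $\theta\rho(\tau)=\pm\, dg$.

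Finally, let $b\in\Dual{\G}(\m_C)$ be killed by $p^m$. For $n\geq m$, the Weil pairing of $\tau$ and $b$ is $g_n(b)/z_n(b)^{p^n}$, up to an inversion fixed by convention. Here $z_n(b)^{p^m}=z_n(b)^{p^m}/z_n(p^mb)$ is the value at $b$ of a function in $1+(s)\OO_C[[s]]$, so $z_n(b)^{p^n}\to1$. Thus $g$ and $\chi_\tau^{\pm1}$ agree on torsion points, and they are equal.
\end{proof}

The next lemma is the link between Witt vectors and de~Rham integrality. The idea of testing all Frobenius translates comes from Fargues' description of Breuil--Kisin--Fargues modules \cite[Lecture 14]{SWBerkeley}; here only $r$ translates are available.

\begin{lemma}\label{approx}
Let $x\in H_0\otimes\Ainf$ satisfy $\theta\varphi^n(x)\in\Lie A_K\otimes_KC$ for $0\leq n<r$. Then $x\in D_0\otimes_{R'}\lambda^{-1}\Bo$.
\end{lemma}

\begin{proof}
We use the following facts, valid for all $p$; see \cite[Theorem 17.5.2]{SWBerkeley} and \cite[\S4]{ALB}. There is a contravariant $\Z_p$-linear functor $\mathfrak{M}$ from $p$-divisible groups over $\OO_C$ to finite free $\Ainf$-modules with a semilinear endomorphism $\varphi$. It sends $\Q_p/\Z_p$ to $(\Ainf,\varphi)$. Its scalar extension to $\Acris$ is naturally and $\varphi$-equivariantly the value on $\Acris$ of the contravariant Dieudonn\'e crystal.

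Put $\mathfrak{M}=\mathfrak{M}(\G_{\OO_C})$. By the last property, $\mathfrak{M}\otimes_{\Ainf}\Bp$ is the dual of $D_0\otimes_{R'}\Bp$, and $\theta$ maps $\mathfrak{M}$ onto $\Hom_{R'}(D_0,\OO_C)$. Each element of $T_0=\Hom(\Q_p/\Z_p,\G_{\OO_C})$ gives a $\varphi$-equivariant map $\mathfrak{M}\to\Ainf$. Identifying $T_0$ with $H_0$ by $\varepsilon$, we get a pairing
\[
(\cdot,\cdot):\mathfrak{M}\times(H_0\otimes\Ainf)\to\Ainf,\qquad\varphi(m,x')=(\varphi m,\varphi x').
\]
By naturality this is the crystalline period pairing, up to a constant $c\in\Z_p^\times$. In terms of (\ref{Xi}), we thus have $(m,x')=c\,t\cdot m(x')$. In particular $\theta(m,x')=0$ whenever $\theta(x')\in\Lie A_K\otimes_KC$.

Apply this to $\varphi^nm$ and $x'=\varphi^nx$. We find that $\theta\varphi^n(m,x)=0$ for $0\leq n<r$, which means that $(m,x)\in\xi_r\Ainf$. By (\ref{lambda}), $m(\lambda x)\in\Bo$ for all $m\in\mathfrak{M}$. Now $\lambda x$ lies in $D_0\otimes_{R'}\Bp$ by (\ref{Xi}), and we have just seen that its image in $D_0\otimes_{R'}C$ pairs integrally with $\Hom_{R'}(D_0,\OO_C)$. That image lies in $D_0\otimes_{R'}\OO_C$, as required.
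\end{proof}

\begin{proof}[Proof of Theorem \ref{maindR}]
Let $u\in M(A)$. By Lemma \ref{compat}(\ref{c1}) we have $\theta(u)=q(u)\in\Lie A$, so by Theorem \ref{main} there is $\gamma\in N(A)$ with $w_0(\gamma)=\theta(u)$. Using (\ref{NinH0}), choose $x\in H_0\otimes\Ainf$ with the same image as $\gamma$ in $H_0\otimes W_r(\OO_C)$. For $n<r$ the element $\theta\varphi^n(x)=w_n(\gamma)$ is invariant, so it lies in $\Lie A_K$. By Lemma \ref{approx}, $x\in D_0\otimes_{R'}\lambda^{-1}\Bo$.

Let $u_0\in D_0$ be as in Lemma \ref{bc}, and choose a splitting $D_0=\omega_0\oplus Q$. Since $\theta(u_0-x)=q(u_0)-w_0(\gamma)=0$ in $H_0\otimes C$, the $Q$-component of $u_0-x$ is divisible by $t$. Its $\omega_0$-component lies in $\omega_0\otimes_{R'}\lambda^{-1}\Bo$. Both assertions of Lemma \ref{bc} now give
\begin{equation}\label{decomposition}
u=x+\eta+tz,\qquad\eta\in\omega_{\Dual{A}}\otimes_R\lambda^{-1}\Bo,\quad z\in D\otimes_K\Bp .
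\end{equation}

Let $\delta\in N(\Dual{A})$, and choose $y\in\Dual{H}\otimes\Ainf$ with the same image in $\Dual{H}\otimes W_r(\OO_C)$. Then $\theta(y)=w_0(\delta)\in\Lie\Dual{A}$, by Theorem \ref{main} for $\Dual{A}$. We pair $y$ with the three terms of (\ref{decomposition}).
\begin{itemize}
\item We have $\langle x,y\rangle\in\xi_r\Ainf$, because $\langle\gamma,\delta\rangle=0$ by (\ref{orth}).
\item We have $\langle\eta,y\rangle\in t\lambda^{-1}\Bo$ by Lemma \ref{compat}(\ref{c2}), because $\omega_{\Dual{A}}$ takes integral values on $\Lie\Dual{A}$.
\item We have $\langle tz,y\rangle\in\Fil^2\Bp$ by (\ref{orth}), because $\theta(z)\in\Lie A_K\otimes_KC$.
\end{itemize}
By (\ref{lambda}) all three lie in $\xi_r\Bo$. Hence $\langle u,\delta\rangle=0$ in $\mathrm{P}_r$, and $u$ satisfies both conditions of the theorem.

Conversely, let $u'\in D$ satisfy the two conditions. The first says that $q(u')\in\Lie A$, so there is $u\in M(A)$ with $\eta':=u'-u\in\omega_{\Dual{A}_K}$. By what we have shown, $\langle\eta',\delta\rangle=0$ in $\mathrm{P}_r$ for all $\delta\in N(\Dual{A})$. Lemma \ref{compat}(\ref{c2}) and (\ref{lambda}) then give
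\[
\eta'(w_0(\delta))\in K\cap\lambda^{-1}\Bo=R .
\]
The elements $w_0(\delta)$ exhaust $\Lie\Dual{A}$. Thus $\eta'\in\omega_{\Dual{A}}$ and $u'\in M(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{TateNeron}]
Let $f:H(A)\to H(B)$ be equivariant. By Theorem \ref{main}(\ref{mainCart}) it induces a map of Cartier modules, and so of formal groups. By (\ref{mainU}) and Yoneda's lemma it induces a homomorphism between the completions along the unipotent radicals, and so between their reduced subschemes. By (\ref{mainPhi}) it induces a map on $\Phi[p^\infty]$. Finally, let $f^t:H(\Dual{B})\to H(\Dual{A})$ be the transpose of $f$. For $u\in M(A)$ we have $\theta(fu)\in w_0(N(B))$, and $\langle fu,\delta\rangle=\langle u,f^t\delta\rangle=0$ for all $\delta\in N(\Dual{B})$. So $fu\in M(B)$ by Theorem \ref{maindR}.
\end{proof}

\section{Applications to integral structures}\label{applications}

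In this section we apply our formulas to curves, to exactness and to twists, and then show that the picture changes in degree two.

Let $X_K$ be a smooth, proper and geometrically connected curve with Jacobian $J_K$. Let $X$ be a proper flat normal model with rational singularities and geometrically reduced closed fiber. Cais \cite[Corollary 5.6]{CaisNeron} proves that the lattice
\[
H^1(X/R):=\mathbf{H}^1(X,\OO_X\to\omega_{X/R})\subset H^1_{\dR}(X_K/K)
\]
equals $M(\Dual{J})$. As he notes, this applies to the Katz--Mazur models of $X(N)$ and $X_1(N)$ over $\Z_p[\zeta_N]$ for all $N$. Since $H(\Dual{J})=H^1_{\et}(X_{\overline K},\Z_p)$, we obtain:

\begin{corollary}\label{curves}
The lattice $H^1(X/R)$ is computed from $H^1_{\et}(X_{\overline K},\Z_p)$ by the formula of Theorem $\ref{maindR}$. Every $G_K$-homomorphism between the first integral \'etale cohomology groups of two such curves respects the lattices $H^1(X/R)$, $H^0(X,\omega_{X/R})$ and $H^1(X,\OO_X)$.\qed
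\end{corollary}

Next we bound the effect of the Witt lifting condition, independently of $A$. Put $\nu=\lceil e/(p-1)\rceil$, so that $\pi^\nu$ divides $p$.

\begin{proposition}\label{sandwich}
We have $\pi^\nu(H(A)\otimes\OO_C)^{G_K}\subset\Lie A\subset(H(A)\otimes\OO_C)^{G_K}$.
\end{proposition}

\begin{proof}
The second inclusion is clear from Theorem \ref{main}. The ideal $\pi^\nu\OO_C$ has divided powers, so $b\mapsto\exp(by)$ is an equivariant $\Z_p$-linear map $\pi^\nu\OO_C\to\Lambda(R[[y]])$. Every invariant element of $H(A)\otimes\pi^\nu\OO_C$ is therefore tangent to an invariant curve, which comes from $A$ by Proposition \ref{discs}.
\end{proof}

\begin{corollary}\label{exact}
If $A_K$ is an abelian subvariety of $B_K$, then the cokernel of $\omega_B\to\omega_A$ is killed by $\pi^\nu$. In particular, for an inclusion of abelian varieties over a number field, the cokernel of the restriction map on N\'eron differentials has squarefree exponent.
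\end{corollary}

\begin{proof}
Since $H(A)$ is saturated in $H(B)$, Proposition \ref{sandwich} gives
\[
\Lie A_K\cap\Lie B\subset(H(A)\otimes\OO_C)^{G_K}\subset\pi^{-\nu}\Lie A .
\]
So the torsion of $\Lie B/\Lie A$ is killed by $\pi^\nu$, and the cokernel in question is dual to this torsion module. The global statement follows by completing at each finite place.
\end{proof}

\begin{remark}
Let $(A_{n,K})_n$ be any projective system of abelian varieties, such as the Jacobians of a tower of curves, and put $\widetilde{T}=\varinjlim T_p(\Dual{A}_{n,K})$. By Theorem \ref{main}, the limit of the Cartier modules is $\Hom_{G_K}(\widetilde{T},W(\OO_C))$. By Proposition \ref{sandwich}, $\varprojlim\Lie A_n$ is a submodule of $\Hom_{G_K}(\widetilde{T},\OO_C)$ with quotient killed by $p$. This is a Hodge--Tate counterpart of the completed comparison hoped for in \cite[\S1]{CaisDualizing}. It holds however wild the reduction becomes along the tower.
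\end{remark}

The following application uses that $W(\OO_C)$ is a ring. With the notation of \S\ref{basechange}, the {\em base change conductor} $c(A_K)$ is the $R'$-length of $\Lie A'/(\Lie A\otimes_RR')$ divided by the ramification index of $L/K$. It is defined in the same way for tori.

\begin{corollary}\label{twists}
Let $Y$ be a free $\Z$-module of rank $n$ on which $G_K$ acts through a finite quotient, with Artin conductor $a(Y)$. Then the twist $Y\otimes A_K$ satisfies
\[
c(Y\otimes A_K)\leq n\,c(A_K)+\tfrac12\,a(Y)\dim A_K .
\]
\end{corollary}

\begin{proof}
Enlarge $L$ so that it splits $Y$. Let $\mathscr{T}$ and $B$ be the N\'eron models of $Y\otimes\Gm$ and $Y\otimes A_K$. Step 1 in the proof of Proposition \ref{discs} applies to formal curves in $\mathscr{T}$, and shows that its Cartier module is $(Y\otimes_\Z W(\OO_C))^{G_K}$. Since $H(B)=Y\otimes_\Z H(A)$, multiplication of Witt vectors pairs this module with $N(A)$ into $N(B)$. Applying $w_0$, we get
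\[
\Lie\mathscr{T}\otimes_R\Lie A\subset\Lie B\subset Y\otimes_\Z\Lie A' .
\]
Comparing indices over $R'$ gives $c(B_K)\leq n\,c(A_K)+c(\mathscr{T}_K)\dim A_K$. Finally, $c(\mathscr{T}_K)=a(Y)/2$ by the theorem of Chai--Yu and de~Shalit \cite{ChaiYu}.
\end{proof}

One might hope that Corollary \ref{curves} extends to regular models in all dimensions. It does not. Let $E$ be an elliptic curve over $\Z_2$ with ordinary reduction and invariant differential $\omega$ generating $\omega_E$. Let $E'$ be the twist of $E_{\Q_2}$ by $L=\Q_2(\sqrt{-1})$. The surfaces $E'\times E'$ and $(E\times E)_{\Q_2}$ become isomorphic over $L$, and $-1$ acts trivially on $H^2$. We thus get a $G_{\Q_2}$-isomorphism between their groups $H^2_{\et}(\cdot,\Z_2)$. The form $\Omega=\mathrm{pr}_1^*\omega\wedge\mathrm{pr}_2^*\omega$ descends to $E'\times E'$, and by functoriality over $L$ the induced isomorphism on de~Rham cohomology sends $\Omega$ to $\Omega$. On the smooth model $E\times E$, the form $\Omega$ generates the lattice of $2$-forms. The surface $E'\times E'$ has a regular proper flat model by \cite{CP}.

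\begin{proposition}\label{degreetwo}
For every regular proper flat model $X$ of $E'\times E'$ over $\Z_2$, we have $\Omega/2\in H^0(X,\omega_{X/\Z_2})$.
\end{proposition}

\begin{proof}
It suffices to check this at the generic point of each component of the closed fiber. Let $v$ be the corresponding valuation. Put $Y=(E\times E)_{\Z_2[\sqrt{-1}]}$, with the involution $\sigma$ acting by $-1$ and by conjugation. The function field of $X$ is the fixed field of $\sigma$. Let $w$ be an extension of $v$ to the function field of $Y$, with value group $\Z$. Let $d$ be the order of the different of $w/v$, and let $\kappa\geq0$ be the discrepancy of $w$ over the regular scheme $Y$. The different of $L/\Q_2$ is $(2)$, so $\Omega/2$ generates $\omega_{Y/\Z_2}$. By the Hurwitz formula, the order at $w$ of $\Omega/2$ as a section of the pullback of $\omega_{X/\Z_2}$ is $\kappa-d$. We must show that $d\leq\kappa$.

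We may assume that $d>0$. Then $\sigma$ fixes $w$, and $\OO_w$ is free of rank two, hence monogenic, over $\OO_v$. It follows that
\begin{equation}\label{diffbound}
d\leq w(\sigma f-f)\qquad\text{for all }f\in\OO_w .
\end{equation}
In particular $\sigma$ acts trivially on the residue field of $w$, so the center of $w$ is one of the four $2$-torsion points of the closed fiber of $Y$. Choose coordinates $z_1,z_2$ on the two factors, defined over $\Z_2$, so that $1-\sqrt{-1}$, $z_1$, $z_2$ are regular parameters there. Put $m=\min(w(z_1),w(z_2))$. A normal crossings pair is log canonical \cite[\S2.1]{Kollar}, so
\[
\kappa+1\geq w(1-\sqrt{-1})+w(z_1)+w(z_2),\qquad\text{whence}\qquad\kappa\geq2m .
\]
The function $\sigma z_j-z_j$ is a local equation for $E[2]$. As $E$ is ordinary, it is congruent modulo $2$ to a unit times $z_j^2$. If $2m<w(2)$, then (\ref{diffbound}) with $f=z_j$, for $j$ such that $w(z_j)=m$, gives $d\leq2m$. Otherwise (\ref{diffbound}) with $f=\sqrt{-1}$ gives $d\leq w(2)\leq2m$. In both cases $d\leq\kappa$.
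\end{proof}

\begin{question}
By Remark \ref{anyH}, the formula of Theorem \ref{maindR} makes sense for a lattice in any de~Rham representation with the same two Hodge--Tate weights as $H(A)$. Does the module it defines always surject onto $w_0(N)$, and is it always compatible with duality? Our proof for abelian varieties uses the existence of the canonical extension over $R$.
\end{question}

\end{document}
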